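\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[mathscr]{euscript}
\usepackage[hidelinks]{hyperref}
\newcommand{\biglip}{\pounds}
\newcommand{\smllip}{\ell}
\newcommand{\glip}[1]{\mathbf{L}(#1)}
\newcommand{\real}{\mathbb{R}}
\newcommand{\nat}{\mathbb{N}}
\newcommand{\epsi}{\varepsilon}
\newcommand{\test}{\mathcal{F}}
\newcommand{\leb}{\mathcal{L}^1}
\newcommand{\mrest}{\mathbin{\llcorner}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Bad}{Bad}
\DeclareMathOperator{\lipa}{lip_a}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{exa}[equation]{Example}
\newtheorem{rem}[equation]{Remark}

\begin{document}
\title{Differentiability spaces and Poincar\'e inequalities}
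\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a converse to Cheeger's differentiation theorem for real-valued
functions. A metric measure space is a Lipschitz differentiability space if
and only if it is pointwise doubling and satisfies, asymptotically at almost
every point, a quadratic Poincar\'e inequality for functions with zero
boundary values. The exponent $2$ is optimal. We also give a purely geometric
characterization: every fine family of arrows can be closed up into a loop
along curve fragments. As consequences, every differentiability space
satisfies a non-homogeneous Poincar\'e inequality without boundary conditions
outside a set of scales of arbitrarily small density, and it is
PI-rectifiable if and only if its blow-ups at almost every point are PI
spaces.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection*{Overview}
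Cheeger \cite{cheeger} proved that Rademacher's Theorem holds in every
\textbf{PI space}, that is, in every complete doubling metric measure space
supporting a Poincar\'e inequality. Spaces in which real-valued Lipschitz
functions are almost everywhere differentiable are now called
\textbf{differentiability spaces}. How much of the Poincar\'e inequality is
forced by differentiability? This has been a basic question of the subject;
see \cite[Introduction]{heinonen}, \cite[Question~1.17]{cks} and
\cite[Sec.~1]{batewald}.

Keith \cite{keith} replaced the Poincar\'e inequality by a weaker
infinitesimal condition. Bate \cite{bate} characterized differentiability
spaces by means of Alberti representations. Schioppa \cite{schioppa} matched
these with the derivations of Weaver \cite{weaver}, and showed that
differentiability amounts to the equality, for each Lipschitz function, of
the pointwise Lipschitz constant and the norm of the Weaver differential.
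These conditions concern one function at a time, and give no estimate which
is uniform over the functions on a ball. It is also pointed out in
\cite[Sec.~1]{schioppa} that a simple geometric characterization was lacking.

For Banach-valued maps the picture is complete. Cheeger and Kleiner \cite{ck}
showed that PI spaces differentiate Lipschitz maps into all Banach spaces
with the Radon--Nikodym property (RNP). By the work of Bate and Li
\cite{bateli} and of Eriksson-Bique \cite{eb}, a space with this stronger
property is \textbf{PI-rectifiable}: up to a null set it is a countable union
of measurable subsets of PI spaces. For real-valued functions this is false.
Schioppa \cite{schioppa-ex} constructed a differentiability space which has a
disconnected blow-up at almost every point, and Bate and Wald \cite{batewald}
found a whole family of differentiability spaces which are not
PI-rectifiable.

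We show that a Poincar\'e inequality is necessary after all, provided that it
is tested on functions with zero boundary values, and that in this form it is
also sufficient (Theorem~\ref{thm:main}). We give a second characterization
which does not mention Lipschitz functions (Theorem~\ref{thm:loops}). We then
determine how a differentiability space can fail to be PI-rectifiable. The
failure is confined to a sparse set of scales (Theorem~\ref{thm:scales}), and
it is always visible in a blow-up (Theorem~\ref{thm:pirect}).

\subsection*{A Poincar\'e inequality with zero boundary values}
Throughout, $(X,d)$ is a complete separable metric space, $\mu$ is a Radon
measure on $X$, and balls are closed. We do not require the dimensions of the
charts of a differentiability space to be bounded, so our differentiability
spaces are the $\sigma$-differentiability spaces of \cite{schioppa}. The
measure $\mu$ is \textbf{pointwise doubling} if
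$\limsup_{r\to0}\mu(B(x,2r))/\mu(B(x,r))<\infty$ for $\mu$-a.e.~$x$.

For $f\colon X\to\real$ we write $\glip f$ for the global Lipschitz constant.
The upper and lower limits of $\sup_{y\in B(x,r)}|f(y)-f(x)|/r$ as $r\to0$
are denoted by $\biglip f(x)$ and $\smllip f(x)$. The \textbf{maximal slope}
of $f$ at $x$ is
\begin{equation}
  Mf(x)=\sup_{y\ne x}\frac{|f(y)-f(x)|}{d(x,y)}.
\end{equation}
It controls the oscillation of $f$ on all balls centred at $x$. Let
$\test(x,R)$ be the set of $1$-Lipschitz functions on $X$ which vanish
outside $B(x,R)$ and satisfy $|f|\le R$.

\begin{defn}
The \textbf{Dirichlet--Poincar\'e inequality} holds at $x$ if there are
constants $C,p\in[2,\infty)$ and a function $\omega$ with
$\lim_{R\to0}\omega(R)=0$ such that, for all small $R$ and all
$f\in\test(x,R)$,
\begin{equation}\label{eq:DP}
  \fint_{B(x,R)}(Mf)^p\,d\mu\le C\fint_{B(x,R)}(\biglip f)^2\,d\mu+\omega(R).
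\end{equation}
\end{defn}

\begin{thm}\label{thm:main}
The space $(X,\mu)$ is a differentiability space if and only if $\mu$ is
pointwise doubling and the Dirichlet--Poincar\'e inequality holds at
$\mu$-a.e.~point.
\end{thm}

In a PI space, Morrey's inequality and the maximal theorem give
$\int(Mf)^p\,d\mu\le C\int(\biglip f)^p\,d\mu$ for large $p$, and hence
\eqref{eq:DP} with $\omega=0$. In general the error term is needed, as one
sees from locally constant functions on a Cantor set of positive length. It
disappears in the blow-ups.

\begin{cor}\label{cor:blowup}
For $\mu$-a.e.~point $x$ of a differentiability space there are $C$ and $p$
such that every blow-up $(Y,\nu)$ at $x$ satisfies
\begin{equation}\label{eq:exact}
  \int_Y(Mu)^p\,d\nu\le C\,\glip u^{p-2}\int_Y(\biglip u)^2\,d\nu
\end{equation}
for all compactly supported Lipschitz functions $u\colon Y\to\real$.
\end{cor}

\begin{exa}
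The inequality \eqref{eq:exact} is compatible with disconnectedness. Take two
copies of $\real^n$, and put a point $a$ of the first copy at distance
$|a|+1+|b|$ from a point $b$ of the second. If $n\ge3$, a compactly supported
$1$-Lipschitz function on $\real^n$ satisfies
$|u(0)|^n\le C\int|\nabla u|^2$. So the jump between the two copies is
controlled by the energy, and \eqref{eq:exact} holds for $p>n$. Loosely
speaking, the two copies are connected through infinity.
\end{exa}

Since $\biglip f\le1$ in \eqref{eq:DP}, raising the exponent $2$ would make
the inequality stronger. This cannot be done.

\begin{thm}\label{thm:sharp}
For each $q>2$ there is a compact Ahlfors regular differentiability space in
which \eqref{eq:DP}, with $(\biglip f)^q$ in place of $(\biglip f)^2$, does
not hold almost everywhere, however $C$, $p$ and $\omega$ are chosen at each
point.
\end{thm}

\subsection*{Arrows and loops}
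A \textbf{path with gaps} from $x$ to $y$ is a $1$-Lipschitz map
$\gamma\colon I\to X$, where $I\subset\real$ is compact, $\gamma(\min I)=x$
and $\gamma(\max I)=y$. For a compact set $A\subset X$ let
\begin{equation}
  d_A(x,y)=\inf_\gamma\leb\bigl([\min I,\max I]\setminus\gamma^{-1}(A)\bigr),
\end{equation}
the infimum being over all such paths. Thus moving along a curve fragment in
$A$ is free, and everything else is paid for by its length. The function
$d_A$ is a pseudodistance on $X$, and $d_A\le d$.

An \textbf{arrow} is a pair $(x,y)$ of distinct points, and $x$ is its
\textbf{tail}. As in Vitali's Covering Theorem, we call a family of arrows
\textbf{fine on $A$} if each point of $A$ is the tail of arbitrarily short
arrows of the family.

\begin{thm}\label{thm:loops}
Fix $\delta\in(0,1)$. The space $(X,\mu)$ is a differentiability space if and
only if the following holds. For every compact $A$ with $\mu(A)>0$, every
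family of arrows which is fine on $A$ contains arrows
$(x_1,y_1),\ldots,(x_k,y_k)$ such that, with $x_{k+1}=x_1$,
\begin{equation}\label{eq:loop}
  \sum_{i=1}^kd_A(y_i,x_{i+1})<\delta\sum_{i=1}^kd(x_i,y_i).
\end{equation}
\end{thm}

In words, finitely many of the arrows can be joined into a loop by fragments
in $A$, leaving gaps whose total length is small compared with that of the
arrows. There is no doubling assumption and no bound on the length of the
fragments. The measure enters only through its null sets.

\subsection*{Structure of differentiability spaces}
We now drop the boundary condition. Given $\delta\in(0,1)$, an integer
$T\ge2$ and $\Lambda\ge1$, we say that the pair $(x,r)$ is
\textbf{$(\delta,T,\Lambda)$-good} if every Lipschitz function $f$ satisfies
\begin{equation}\label{eq:good}
  \sup_{y\in B(x,r)}\frac{|f(y)-f(x)|}{r}
  \le\Lambda\fint_{B(x,Tr)}\biglip f\,d\mu+\delta\,\glip f.
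\end{equation}
This is a variant of the non-homogeneous Poincar\'e inequality of Bate and Li
\cite{bateli}. It need not hold at all small scales, but it holds at most of
them.

\begin{thm}\label{thm:scales}
For $\mu$-a.e.~point $x$ of a differentiability space there are $C$ and $p$
with the following property. For all $\delta$ and $T$ there is $\Lambda$ such
that the set of $k\in\nat$ for which $(x,2^{-k})$ is not
$(\delta,T,\Lambda)$-good has upper density at most
\begin{equation}
  C\,\delta^{-p}\,\frac{(\log T)^p}{T^2}.
\end{equation}
\end{thm}

A metric measure space has the \textbf{constancy property} if each Lipschitz
function $f$ with $\biglip f=0$ a.e.~is constant. PI spaces have this
property.

\begin{thm}\label{thm:pirect}
The following are equivalent:
\begin{enumerate}
\item $(X,\mu)$ is a differentiability space in which Lipschitz maps into RNP
Banach spaces are $\mu$-a.e.~differentiable. Equivalently \cite{bateli,eb},
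it is a PI-rectifiable differentiability space.
\item $(X,\mu)$ is a differentiability space and, at $\mu$-a.e.~point, every
blow-up is a PI space.
\item $(X,\mu)$ is a differentiability space and, at $\mu$-a.e.~point, every
blow-up has the constancy property.
\item $(X,\mu)$ is a differentiability space and, for $\mu$-a.e.~$x$ and
every $\delta$, there are $T$ and $\Lambda$ such that $(x,r)$ is
$(\delta,T,\Lambda)$-good for all small $r$.
\item For every compact $A\subset X$ and $\mu$-a.e.~$x\in A$, one has
$d_A(x,y)=o(d(x,y))$ as $y\to x$.
\end{enumerate}
\end{thm}

The implications (1)$\Rightarrow$(2)$\Rightarrow$(3) are known, and the
equivalence of (1) and (4) is in substance due to Bate and Li. What is new is
that (3) implies (1), and that (5) is equivalent to (1). Condition (5) is the
loop condition with a single arrow. So the difference between
differentiability and PI-rectifiability is the difference between closing up
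arrows collectively and closing them up one at a time.

We do not know whether the error term in \eqref{eq:DP} can always be removed
by embedding pieces of $X$ in larger doubling spaces, as is done in \cite{eb}
in the RNP case.

\subsection*{Technical tools}
The main tool is a random series of Lipschitz functions
(Subsection~\ref{subsec:series}). Functions living at widely separated scales
are summed in \cite[Sec.~4]{bate} and \cite[Subsec.~5.3]{schioppa}. There
each summand is steep at most points, and the small-scale Lipschitz constants
are summable. Our summands are steep only on a small fraction of the space,
and their gradients are only square summable. We make the series of gradients
converge by choosing random signs, as in the continuity principles of Stein
\cite{stein} and Nikishin \cite{nikishin}. This is the source of the exponent
$2$. Orthogonality also plays a central part in the examples of
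\cite{schioppa-ex,batewald}.

The second tool prescribes the differentials of many functions on a common
large set (Subsection~\ref{subsec:lusin}). It is a variant of Alberti's
Lusin-type theorem for gradients \cite{alberti}, which G.~C.~David
\cite{david} extended to PI spaces.

We also borrow three classical devices: Lipschitz truncation, used for
Poincar\'e inequalities by Keith and Zhong \cite{kz}; Rockafellar's potential
for a cyclically monotone set \cite{rockafellar}; and Bourgain's random
distance functions \cite{bourgain}.

\section{Preliminaries}
\subsection{Derivations and fragments}
We collect here what we need from \cite{schioppa}. A \textbf{fragment} is a
bi-Lipschitz map from a compact subset of $\real$ of positive measure into
$X$. A \textbf{derivation} is a bounded linear map from the bounded Lipschitz
functions to $L^\infty(\mu)$ which obeys the product rule and is weak*
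continuous. Here weak* convergence of a bounded sequence of Lipschitz
functions means pointwise convergence. Derivations are local and extend to
all Lipschitz functions. They form an $L^\infty(\mu)$-module
$\mathscr X(\mu)$. A Lipschitz function $f$ defines an element $df$ of the
dual module, whose local norm we denote by $|df|$.

A \textbf{chart} is a Borel set $U$ with a Lipschitz map
$\varphi\colon X\to\real^n$, $n\ge0$, such that, for each Lipschitz $f$ and
a.e.~$x\in U$, there is a unique $\nabla f(x)\in\real^n$ with
$\biglip(f-\nabla f(x)\cdot\varphi)(x)=0$. The space $(X,\mu)$ is a
differentiability space if countably many charts cover almost all of it.

\begin{thm}[Schioppa]\label{thm:sch}
Let $f\colon X\to\real$ be Lipschitz and let $K\subset X$ be compact.
\begin{enumerate}
\item One has $|df|\le\biglip f$ a.e., and $df=0$ a.e.~on any Borel set on
which $f$ is constant. In particular, $df$ on $K$ depends only on $f|_K$.
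\item One has $df=0$ a.e.~on $K$ if and only if there is a Borel set
$S\subset K$ with $\mu(K\setminus S)=0$ such that $(f\circ\gamma)'=0$ a.e.~on
$\gamma^{-1}(S)$ for every fragment $\gamma$ in $K$.
\item Suppose that $\glip f\le1$ and that $(f\circ\gamma)'=0$ a.e.~for every
fragment in $K$. Then $f|_K$ is a uniform limit of $1$-Lipschitz functions
$g_k\colon K\to\real$ such that a.e.~point of $K$ has a neighbourhood in $K$
on which $g_k$ is $\frac1k$-Lipschitz.
\item If $K$ is a doubling metric space, almost all of it is covered by
countably many compact sets $K'$ for which there are a basis
$D_1,\ldots,D_n$ of $\mathscr X(\mu\mrest K')$ and a Lipschitz map
$\varphi\colon X\to\real^n$ with $D_i\varphi_j=\delta_{ij}$ on $K'$.
\item In a differentiability space, $|df|=\smllip f=\biglip f$ a.e., and the
components of $\nabla$ in a chart are derivations.
\end{enumerate}
\end{thm}

Points (1) and (2) are in \cite[Subsecs.~2.2 and~3.3]{schioppa}. Point (3) is
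the approximation scheme of \cite[Subsec.~5.1]{schioppa}. Point (4) follows
from \cite[Subsecs.~2.2 and~5.2]{schioppa}, as in the proofs of
\cite[Subsec.~4.2]{schioppa}, and (5) is in \cite[Sec.~4]{schioppa}. We
rephrase (2) in terms of $d_A$.

\begin{lem}\label{lem:dA}
Let $f\colon X\to\real$ be Lipschitz.
\begin{enumerate}
\item If $A$ is compact and $|f(x)-f(y)|\le d_A(x,y)$ for $x,y\in A$, then
$df=0$ a.e.~on $A$.
\item Suppose that $df=0$ a.e.~on a Borel set $E$ of finite measure, and let
$\eta>0$. There is a compact $A\subset E$ with $\mu(E\setminus A)<\eta$ such
that every Lipschitz $g\colon X\to\real$ which agrees with $f$ on $A$
satisfies $|g(x)-g(y)|\le\glip g\,d_A(x,y)$ for all $x,y\in X$.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), let $\gamma\colon I\to A$ be a fragment, rescaled to be
$1$-Lipschitz. For $s<t$ in $I$ we have
$|f(\gamma(t))-f(\gamma(s))|\le\leb([s,t]\setminus I)$. So
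$(f\circ\gamma)'=0$ at density points of $I$, and
Theorem~\ref{thm:sch}(2) applies.

For (2), Theorem~\ref{thm:sch}(2) and inner regularity give a compact $A$
with $\mu(E\setminus A)<\eta$ such that $(f\circ\gamma)'=0$ a.e.~for every
fragment in $A$. Let $\gamma\colon I\to X$ be a path with gaps. Extend
$g\circ\gamma$ to a $\glip g$-Lipschitz function on $[\min I,\max I]$. Its
derivative vanishes a.e.~on $\gamma^{-1}(A)$. Indeed, otherwise the
derivative would be nonzero on a compact subset of $\gamma^{-1}(A)$ of
positive measure on which $g\circ\gamma$, and hence $\gamma$, is
bi-Lipschitz. Integrating the derivative gives the claim.
\end{proof}

\subsection{Porosity and uniform pieces}
We say that $\mu$ \textbf{annihilates porous sets} if, for each closed $A$
and a.e.~$x\in A$,
\begin{equation}\label{eq:nonporous}
  \dist(y,A)=o(d(x,y))\quad\text{as $y\to x$.}
\end{equation}
At such a point, $\biglip f(x)$ can be computed in $A$ for every Lipschitz
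$f$. A measure which annihilates porous sets is pointwise doubling
\cite[Thm.~3.6]{mmpz}. Differentiability spaces have both properties
\cite{batespeight}. For a pointwise doubling measure, Vitali's Covering
Theorem holds for arbitrary subsets of $X$, and so does Lebesgue's
Differentiation Theorem \cite[Sec.~3.4]{hkst}. Moreover, countably many
compact doubling sets cover almost all of $X$ \cite[Sec.~8]{bate}.

\begin{defn}
A \textbf{uniform piece} of a differentiability space is a compact subset $K$
of a chart $(U,\varphi)$ for which there are $D\ge2$ and $r_0>0$ such that,
for all $z\in K$ and $r\in(0,r_0]$,
\begin{align}
  \smllip(c\cdot\varphi)(z)&\ge|c|/D&&(c\in\real^n),\label{eq:unif1}\\
  0<\mu(B(z,10r))&\le D\,\mu(B(y,r/20))<\infty&&(y\in B(z,r)).\label{eq:unif2}
\end{align}
\end{defn}

We write $s=\log_2D$. By \eqref{eq:unif1}, $|\nabla f|\le D\,\biglip f$
a.e.~on $K$. By \eqref{eq:unif2},
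\begin{equation}\label{eq:growth}
  \mu(B(z,tr))\le(2t)^s\mu(B(z,r))\qquad(z\in K,\ t\ge1,\ tr\le r_0).
\end{equation}

\begin{lem}\label{lem:uniform}
Countably many uniform pieces cover almost all of a differentiability space.
\end{lem}
\begin{proof}
By uniqueness of gradients, $c\mapsto\biglip(c\cdot\varphi)(z)$ is a norm for
a.e.~$z$ in a chart. By Theorem~\ref{thm:sch}(5), for a.e.~$z$ it agrees with
$\smllip(c\cdot\varphi)(z)$ for all rational $c$, and so for all $c$. This
gives \eqref{eq:unif1} with a constant depending on $z$.

Almost all of $X$ is covered by countably many compact sets $A$ on each of
which $0<\mu(B(z,2r))\le N\mu(B(z,r))<\infty$ for $r\le1/N$, with $N$
depending on $A$. Suppose that \eqref{eq:nonporous} holds at $z\in A$ and
that $r$ is small. Each $y\in B(z,r)$ is then within $r/40$ of some
$y'\in A$. As $B(z,10r)\subset B(y',12r)$ and $B(y',r/40)\subset B(y,r/20)$,
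we get \eqref{eq:unif2} with constant $N^9$. Now sort the points according to
their constants and use inner regularity.
\end{proof}

\subsection{Blow-ups}\label{subsec:blowups}
A \textbf{blow-up} at $x$ is a pointed measured Gromov--Hausdorff limit
$(Y,\nu,o)$ of spaces
\[
  (X_k,\mu_k,x)=\bigl((X,d/r_k),\ \mu/\mu(B(x,r_k)),\ x\bigr),\qquad r_k\to0.
\]
At a.e.~point of a differentiability space, every such sequence has a
convergent subsequence, and the limit is a proper space with a doubling
measure; see \cite{cks,bateli}. We regard the $X_k$ and $Y$ as subsets of a
common separable metric space $Z$. On bounded sets, the $X_k$ then converge
to $Y$ in the Hausdorff sense and the $\mu_k$ converge weakly to $\nu$.
Convergence of $1$-Lipschitz functions on the $X_k$ means pointwise
convergence of $1$-Lipschitz extensions to $Z$.

\begin{lem}\label{lem:lsc}
Suppose that the $1$-Lipschitz functions $u_k\colon X_k\to\real$ converge to
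$u\colon Y\to\real$. Then, for $R'<R$ and $p\ge1$,
\[
  \int_{B(o,R')}(Mu)^p\,d\nu\le
  \liminf_{k\to\infty}\int_{B_{X_k}(x,R)}(Mu_k)^p\,d\mu_k .
\]
\end{lem}
\begin{proof}
Let $\{y_i\}$ be dense in $Y$. On $Y$, the function $Mu$ is the increasing
limit of the continuous functions
\[
  v_j(z)=\max_{i\le j}\frac{|u(z)-u(y_i)|}{d(z,y_i)+1/j},
\]
which are defined on $Z$. Fix $j$ and approximate $y_1,\ldots,y_j$ by points
of $X_k$. Since $Y$ is proper, we get $Mu_k\ge v_j-o(1)$ uniformly on
$B_{X_k}(x,R)$. Now use weak convergence of the measures, and let
$j\to\infty$.
\end{proof}

\section{Characterizations of differentiability spaces}
\subsection{From differentiability to the Poincar\'e inequality}
In this subsection we prove necessity in Theorem~\ref{thm:main}. The starting
point is an estimate for one level set of $Mf$, whose proof is postponed to
Subsection~\ref{subsec:series}.

\begin{thm}\label{thm:weak}
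For $\mu$-a.e.~point $x$ of a differentiability space there is $C_0$ such
that, uniformly over $f\in\test(x,R)$ as $R\to0$,
\begin{equation}\label{eq:weak}
  \mu\{Mf>\tfrac14\}\le C_0\int_X(\biglip f)^2\,d\mu+o\bigl(\mu(B(x,R))\bigr).
\end{equation}
\end{thm}

The right hand side is linear in the energy. This allows us to iterate the
estimate, losing only a constant factor each time the level is halved.

\begin{proof}[Proof of necessity in Theorem~\ref{thm:main}]
We already know that $\mu$ is pointwise doubling. Let $x$ be a point of a
uniform piece $K$ at which $K$ has density one and \eqref{eq:weak} holds. For
$f\in\test(x,R)$ put
\[
  m(\lambda)=\mu\{Mf>\lambda\},\qquad
  \mathcal E=\int_X(\biglip f)^2\,d\mu=\int_{B(x,R)}(\biglip f)^2\,d\mu .
\]
We write $\mathbf o$ for any quantity which is $o(\mu(B(x,R)))$, uniformly in
$f$, for fixed $\lambda$. By \eqref{eq:growth}, multiplying $R$ by a constant
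does not change the meaning of $\mathbf o$.

Fix $\lambda\in(0,1]$ and assume that $4R/\lambda\le r_0$. The set
$\Omega=\{Mf>\lambda\}$ is open and lies in $B(x,2R/\lambda)$. On
$G=X\setminus\Omega$ the function $f$ is $\lambda$-Lipschitz. Let $g$ be a
$\lambda$-Lipschitz extension of $f|_G$ with $|g|\le R$. Then
$g/\lambda\in\test(x,2R/\lambda)$. Also $\biglip g=\biglip f$ a.e.~on $G$, by
\eqref{eq:nonporous}. So \eqref{eq:weak} gives
\begin{equation}\label{eq:trunc}
  \mu\{Mg>\lambda/4\}\le C_0\bigl(\lambda^{-2}\mathcal E+m(\lambda)\bigr)
  +\mathbf o .
\end{equation}

The set $\{Mf>\lambda/2\}$ lies in $B(x,5R/\lambda)$, so its part outside $K$
has measure $\mathbf o$. Consider $z\in K\cap G$ with $Mf(z)>\lambda/2$.
Choose $y$ such that $|f(y)-f(z)|>\lambda r/2$, where $r=d(y,z)$. Note that
$r<4R/\lambda$. There are two cases.

If some $y'\in G$ satisfies $d(y,y')<r/10$, then
$|f(y)-f(y')|\le\lambda r/10$. Therefore
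\[
  |g(y')-g(z)|=|f(y')-f(z)|>\tfrac25\lambda r>\tfrac14\lambda\,d(y',z),
\]
and $z$ belongs to the set estimated in \eqref{eq:trunc}.

Otherwise $B(y,r/20)\subset\Omega$, and \eqref{eq:unif2} gives
$\mu(B(z,10r))\le D\,\mu(\Omega\cap B(z,2r))$. By the $5r$-covering lemma,
the points $z$ of this kind lie in a set of measure at most $D\,m(\lambda)$.

Adding up, we obtain
\begin{equation}
  m(\lambda/2)\le(1+D+C_0)\,m(\lambda)+C_0\lambda^{-2}\mathcal E+\mathbf o .
\end{equation}
As $m(1)=0$, induction gives $m(2^{-j})\le N^j\mathcal E+\mathbf o$ for each
$j$, where $N=4+D+2C_0$. Choose $p$ with $2^p\ge2N$. For each $J$,
\begin{align*}
  \int_{B(x,R)}(Mf)^p\,d\mu
  &\le\sum_{j=1}^J2^{-(j-1)p}\,m(2^{-j})+2^{-Jp}\mu(B(x,R))\\
  &\le2^p\mathcal E+2^{-Jp}\mu(B(x,R))+\mathbf o .
\end{align*}
Since $J$ is arbitrary, this is \eqref{eq:DP} with $C=2^p$.
\end{proof}

\subsection{From the Poincar\'e inequality to differentiability}
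We first reduce differentiability to a statement about functions whose
differential vanishes. This uses the next lemma, which is proved in
Subsection~\ref{subsec:lusin}.

\begin{lem}\label{lem:lusin}
Let $K\subset X$ be compact, let $\varphi\colon X\to\real^n$ be Lipschitz and
let $\eta>0$. There is $C_1$ with the following property. Given any finite
family of Borel maps $a_i\colon K\to\real^n$ with $|a_i|\le\alpha$, there are
a compact $A\subset K$ with $\mu(K\setminus A)\le\eta$ and
$C_1\alpha$-Lipschitz functions $h_i\colon X\to\real$ such that
$dh_i=a_i\cdot d\varphi$ a.e.~on $A$ and, for each $x\in A$,
\begin{equation}\label{eq:lusin}
  h_i(y)-h_i(x)=a_i(x)\cdot(\varphi(y)-\varphi(x))+o(d(x,y))
  \quad\text{as $A\ni y\to x$.}
\end{equation}
\end{lem}

The following criterion is close to those of \cite[Subsec.~4.2]{schioppa} and
\cite[Thm.~1.7]{bes}. Those involve all functions with small differential,
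whereas we need only the case of zero differential.

\begin{lem}\label{lem:criterion}
The space $(X,\mu)$ is a differentiability space if and only if each
Lipschitz function $f$ satisfies $\biglip f=0$ a.e.~on $\{|df|=0\}$.
\end{lem}
\begin{proof}
Necessity is Theorem~\ref{thm:sch}(5). For sufficiency, apply the condition
to $f=\dist(\cdot,A)$ with $A$ closed. It shows that $\mu$ annihilates porous
sets. So almost all of $X$ is covered by countably many compact sets $K$
carrying a basis $D_1,\ldots,D_n$ and a map $\varphi$ as in
Theorem~\ref{thm:sch}(4). We show that $(K,\varphi)$ is a chart.

Given a Lipschitz function $f$, put $a=(D_1f,\ldots,D_nf)$, so that
$df=a\cdot d\varphi$ on $K$. Apply Lemma~\ref{lem:lusin} to $a$, obtaining
$A$ and $h$. Then $d(f-h)=0$ a.e.~on $A$, and so $\biglip(f-h)=0$ a.e.~on
$A$. With \eqref{eq:lusin} and \eqref{eq:nonporous}, this gives
$\biglip(f-a(x)\cdot\varphi)(x)=0$ for a.e.~$x\in A$. As $\eta$ is arbitrary,
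the same holds for a.e.~$x\in K$. Finally, at a.e.~point of $K$ we have
$|c_i|\le\|D_i\|\,\biglip(c\cdot\varphi)$ for all rational $c$, hence for all
$c$. This gives uniqueness.
\end{proof}

To impose zero boundary values on a function, we fold its range and then cut
it off. Given a ball $B(x,R)$, a number $\theta\in(0,\frac12]$ and a
$1$-Lipschitz function $f$, put
\begin{equation}
  f^{R,\theta}=\tfrac12\,
  \min\Bigl(1,\bigl(2-\tfrac2Rd(x,\cdot)\bigr)_+\Bigr)\,
  \dist(f,2\theta R\,\mathbb Z).
\end{equation}
The last factor is at most $\theta R$, and it has the same pointwise
Lipschitz constants as $f$. So $\glip{f^{R,\theta}}\le\frac12+\theta$ and
$\biglip f^{R,\theta}\le\frac12\biglip f+\theta$. In particular,
\begin{equation}\label{eq:fold}
\begin{gathered}
  f^{R,\theta}\in\test(x,R),\qquad
  (\biglip f^{R,\theta})^2\le\biglip f+2\theta^2,\\
  Mf^{R,\theta}\ge\tfrac12\biglip f\quad\text{on $B(x,R/3)$.}
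\end{gathered}
\end{equation}

\begin{proof}[Proof of sufficiency in Theorem~\ref{thm:main}]
Call $f$ \textbf{flat} on a Borel set $A$ if it is a pointwise limit of
$1$-Lipschitz functions $f_k$ with $\biglip f_k\to0$ a.e.~on $A$. We claim
that then $\biglip f=0$ a.e.~on $A$.

Let $x\in A$ be a density point of $A$ and a Lebesgue point of $\biglip f$,
at which $\mu$ is pointwise doubling and \eqref{eq:DP} holds. Write
$B=B(x,R)$. Since $f_k^{R,\theta}\to f^{R,\theta}$ pointwise, we have
$Mf^{R,\theta}\le\liminf_kMf_k^{R,\theta}$. Apply \eqref{eq:DP} to
$f_k^{R,\theta}$. By \eqref{eq:fold} and Fatou's Lemma,
\[
  \int_{B(x,R/3)}(\tfrac12\biglip f)^p\,d\mu\le
  C\mu(B\setminus A)+\bigl(2C\theta^2+\omega(R)\bigr)\mu(B).
\]
Divide by $\mu(B(x,R/3))$, let $R\to0$, and then let $\theta\to0$. We get
$\biglip f(x)=0$, which proves the claim.

If $A$ is closed, then $\dist(\cdot,A)$ is flat on $A$, being the limit of
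$(\dist(\cdot,A)-\frac1k)_+$. So $\mu$ annihilates porous sets.

Now let $f$ be $1$-Lipschitz. By Theorem~\ref{thm:sch}(2), almost all of
$\{|df|=0\}$ is covered by countably many compact sets $K$ to which
Theorem~\ref{thm:sch}(3) applies. The McShane extensions of the resulting
$g_k$ converge to the McShane extension $\tilde f$ of $f|_K$. By
\eqref{eq:nonporous}, they satisfy $\biglip g_k\le\frac1k$ a.e.~on $K$. So
$\tilde f$ is flat on $K$, and $\biglip f=\biglip\tilde f=0$ a.e.~on $K$.
Lemma~\ref{lem:criterion} finishes the proof.
\end{proof}

\subsection{Geometric characterization}
The proof of Theorem~\ref{thm:loops} rests on a duality. A family of arrows
with no loop admits a potential which increases along the arrows and is
constant along the fragments in $A$.

\begin{proof}[Proof of Theorem~\ref{thm:loops}]
Suppose that $\mu(A)>0$ and that some family of arrows, fine on $A$, contains
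no loop satisfying \eqref{eq:loop}. Fix $y_0\in X$ and define
\[
  f(z)=\sup\Bigl\{\delta\sum_{i=1}^kd(x_i,y_i)
  -\sum_{i=0}^kd_A(y_i,x_{i+1})\Bigr\}.
\]
Here the supremum is over all $k\ge0$ and all arrows
$(x_1,y_1),\ldots,(x_k,y_k)$ of the family, and $x_{k+1}=z$. For $k\ge1$ we
have
\[
  d_A(y_k,x_1)\le d_A(y_k,z)+d_A(z,y_0)+d_A(y_0,x_1),
\]
so the failure of \eqref{eq:loop} gives $f(z)\le d_A(z,y_0)<\infty$. The
function $f$ is $1$-Lipschitz for $d_A$, being a supremum of such functions.
By Lemma~\ref{lem:dA}(1), $df=0$ a.e.~on $A$. On the other hand, appending an
arrow $(x,y)$ to a chain ending at $x$ shows that
$f(y)\ge f(x)+\delta\,d(x,y)$. So $\biglip f\ge\delta$ on $A$, and $X$ is not
a differentiability space.

Conversely, suppose that $X$ is not a differentiability space. By
Lemma~\ref{lem:criterion}, some Lipschitz $f$ satisfies $|df|=0<\biglip f$ on
a set of positive measure. Multiply $f$ by a suitable nonzero constant and
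apply Egorov's Theorem. We find $r>0$ and a compact set $E$ with $\mu(E)>0$
and $\diam E\le r$ such that $df=0$ a.e.~on $E$ and, for all $x\in E$,
\[
  \limsup_{y\to x}\frac{f(y)-f(x)}{d(x,y)}>\delta,\qquad
  |f(y)-f(x)|\le d(x,y)\quad(y\in B(x,2r)).
\]
Let $A\subset E$ be a compact set of positive measure given by
Lemma~\ref{lem:dA}(2). Consider the arrows $(x,y)$ with $x\in A$,
$d(x,y)\le r$ and $f(y)-f(x)>\delta\,d(x,y)$. This family is fine on $A$.

If $(x,y)$ is one of these arrows, then $f$ is $1$-Lipschitz on $A\cup\{y\}$.
Applying Lemma~\ref{lem:dA}(2) to a $1$-Lipschitz extension from that set, we
get $f(y)-f(x')\le d_A(y,x')$ for all $x'\in A$. So any finite sequence of
these arrows satisfies, with $x_{k+1}=x_1$,
\[
  \delta\sum_id(x_i,y_i)<\sum_i\bigl(f(y_i)-f(x_i)\bigr)
  =\sum_i\bigl(f(y_i)-f(x_{i+1})\bigr)\le\sum_id_A(y_i,x_{i+1}),
\]
and \eqref{eq:loop} fails.
\end{proof}

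\section{Structure of differentiability spaces}
\subsection{The Poincar\'e inequality at most scales}
In this subsection we prove Theorem~\ref{thm:scales}. A pair which is not
good gives a test function for \eqref{eq:DP}.

\begin{lem}\label{lem:bad}
Suppose that $(z,r)$ is not $(\delta,T,\Lambda)$-good. Then there are
$y\in B(z,r)$, a $2$-Lipschitz function $g\colon X\to[0,r]$ and a Borel
function $w\colon X\to[0,1]$, both vanishing outside $B(z,Tr)$, such that
\[
  g(y)-g(z)\ge\frac{\delta r}2,\qquad\biglip g\le\frac1T+w,\qquad
  \int w\,d\mu\le\frac{\mu(B(z,Tr))}{\Lambda}.
\]
\end{lem}
\begin{proof}
Let $f$ violate \eqref{eq:good}, normalized so that $\glip f=1$. The left
hand side of \eqref{eq:good} is at most $1$. Hence
$\fint_{B(z,Tr)}\biglip f\,d\mu\le1/\Lambda$, and $|f(y)-f(z)|>\delta r$ for
some $y\in B(z,r)$. Take $w=\chi_{B(z,Tr)}\biglip f$ and
\[
  g=\Bigl(1-\frac{d(z,\cdot)}{Tr}\Bigr)_+\min\bigl(|f-f(z)|,r\bigr).
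  \qedhere
\]
\end{proof}

We have to merge many such functions into one without adding up their slopes.
For this we use the following form of Bourgain's theorem \cite{bourgain}; see
\cite[Sec.~15.7]{matousek}. On a metric space with at most $N$ points,
$N\ge2$, there is a random $1$-Lipschitz function $h$ such that
\begin{equation}\label{eq:bourgain}
  \mathbb E\,|h(a)-h(b)|\ge\frac{c\,d(a,b)}{\log N}\quad\text{for all $a,b$,}
\end{equation}
where $c>0$ is absolute. The logarithmic loss is harmless because the left
hand side of \eqref{eq:DP} involves a fixed power of the slope.

\begin{proof}[Proof of Theorem~\ref{thm:scales}]
It suffices to consider rational $\delta$. Fix $\delta$, $T$, a uniform piece
$K$, integers $C$ and $p$, and a rational $R_0>0$. Let $U$ be the set of
$x\in K$ at which \eqref{eq:DP} holds for all $R\le R_0$, with constants $C$
and $p$ and with error at most $T^{-2}$. For fixed $\delta$ and $T$,
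countably many sets $U$ cover almost all of $X$. The parameters $K$, $C$, $p$
used for a given point can be chosen independently of $\delta$ and $T$. We
will not need $U$ to be measurable. Put
\[
  \Lambda=T^{s+2},\qquad\eta=\delta^{-p}(\log T)^pT^{-2},
\]
and let $\Bad(r)$ be the set of $z\in U$ for which $(z,r)$ is not
$(\delta,T,\Lambda)$-good. Below, $r$ is small in terms of $T$, $R_0$ and
$K$. The constants implied by $\lesssim$ depend only on $D$, $C$ and $p$.

\emph{Step 1: one scale.} We show that, for $x\in U$,
\begin{equation}\label{eq:onescale}
  \mu\bigl\{\dist\bigl(\cdot,\Bad(r)\cap B(x,Tr)\bigr)<r\bigr\}
  \le C_2\,\eta\,\mu(B(x,Tr/2)),\qquad C_2\lesssim1 .
\end{equation}
Choose a maximal set of points $z_1,\ldots,z_N\in\Bad(r)\cap B(x,Tr)$ at
mutual distances greater than $r$. We may assume that $N\ge1$. By
\eqref{eq:growth}, $N\le(12T)^s$. Let $y_i$, $g_i$, $w_i$ be given by
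Lemma~\ref{lem:bad}, and let $G=(g_1,\ldots,g_N)\colon X\to\ell_\infty^N$.

Apply \eqref{eq:bourgain} to the points $G(z_i)$ and $G(y_i)$. Extend $h$ to
a $1$-Lipschitz function on $\ell^N_\infty$, and subtract a constant so that
$h(0)=0$. Then $u=\frac12h\circ G$ belongs to $\test(x,2Tr)$, and
$\biglip u\le\frac1T+\max_iw_i$. Hence
\[
  \int(\biglip u)^2\,d\mu\le
  \Bigl(\frac2{T^2}+\frac{2N}\Lambda\Bigr)\mu(B(x,2Tr))
  \lesssim T^{-2}\mu(B(x,2Tr)).
\]
On $B(z_i,r)$ we have $Mu\ge|u(y_i)-u(z_i)|/(3r)$. So, by
\eqref{eq:bourgain} and Jensen's inequality,
$\mathbb E\,(Mu)^p\gtrsim(\delta/\log T)^p$ on that ball. The balls
$B(z_i,r/2)$ are disjoint. Averaging \eqref{eq:DP} over $h$ therefore gives
\[
  \sum_i\mu(B(z_i,r/2))\lesssim\eta\,\mu(B(x,2Tr)).
\]
The balls $B(z_i,2r)$ cover the set in \eqref{eq:onescale}, so
\eqref{eq:onescale} follows from \eqref{eq:growth}.

\emph{Step 2: several scales.} Let $r_1,r_2,\ldots$ be small radii with
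$r_j\le r_{j-1}/T$. Put $I_j=\Bad(r_1)\cap\dots\cap\Bad(r_j)$, and let $V_j$
be the open $r_j$-neighbourhood of $I_j$. Let $V_0$ be a fixed open
neighbourhood of $K$ of finite measure.

Choose a maximal set of points $x_l\in I_j$ at mutual distances greater than
$Tr_j$. The balls $B(x_l,Tr_j)$ cover $I_j$. The balls $B(x_l,Tr_j/2)$ are
disjoint and lie in $V_{j-1}$. Summing \eqref{eq:onescale} over $l$ gives
$\mu(V_j)\le C_2\eta\,\mu(V_{j-1})$, and so
\begin{equation}\label{eq:manyscales}
  \mu(V_j)\le(C_2\eta)^j\mu(V_0).
\end{equation}

\emph{Step 3: density.} Fix $m$ with $2^m\ge T$, and an arithmetic
progression of integers with difference $m$ and large first term. Put
$\gamma=2eC_2\eta$; we may assume that $\gamma<1$. Consider the points which
lie in $\Bad(2^{-k})$ for at least $j=\lceil\gamma n\rceil$ of the first $n$
terms $k$ of the progression. By \eqref{eq:manyscales}, they lie in a set of
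measure at most
\[
  \binom nj(C_2\eta)^j\mu(V_0)\le
  \Bigl(\frac{enC_2\eta}{j}\Bigr)^j\mu(V_0)\le2^{-\gamma n}\mu(V_0).
\]
This is summable in $n$. Apply the Borel--Cantelli Lemma to one progression
in each residue class modulo $m$. For a.e.~$x\in U$, the set
$\{k:x\in\Bad(2^{-k})\}$ has upper density at most $\gamma$.
\end{proof}

\subsection{Blow-ups and PI-rectifiability}
We first pass \eqref{eq:DP} to the limit, and then prove
Theorem~\ref{thm:pirect}.

\begin{proof}[Proof of Corollary~\ref{cor:blowup}]
We use the notation of Subsection~\ref{subsec:blowups}, and assume that
$\glip u\le1$. Let $\lipa u(y)=\lim_{r\to0}\glip{u|_{B(y,r)}}$ be the
asymptotic Lipschitz constant, which is upper semicontinuous. Given
$\epsi>0$, by \cite{dgp} there is a $(1+\epsi)$-Lipschitz extension $\bar u$
of $u$ to $Z$, bounded and with bounded support, such that
$\lipa\bar u=\lipa u$ on $Y$. By weak convergence,
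\[
  \limsup_{k\to\infty}\int(\lipa\bar u)^2\,d\mu_k\le\int_Y(\lipa u)^2\,d\nu .
\]
For large $R$ and $k$, the function $r_k\bar u|_{X_k}/(1+\epsi)$ belongs to
$\test(x,Rr_k)$. Apply \eqref{eq:DP} to it and use Lemma~\ref{lem:lsc}.
Letting $R\to\infty$ and $\epsi\to0$, we get
\[
  \int_Y(Mu)^p\,d\nu\le C\int_Y(\lipa u)^2\,d\nu .
\]
By \cite[Thm.~1.5]{bes}, $u$ is a pointwise limit of $1$-Lipschitz functions
$u_j$ with $|u_j|\le|u|$ such that $\lipa u_j$ converges a.e.~to the minimal
$*$-upper gradient of $u$, which is at most $\biglip u$. Apply the last
inequality to $u_j$, and use Fatou's Lemma on the left and dominated
convergence on the right.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pirect}]
That (1) implies (2) follows from \cite{eb} and the stability of PI spaces
under measured Gromov--Hausdorff limits \cite[Sec.~9]{cheeger}. Clearly (2)
implies (3).

\emph{(3) implies (4).} Let $x$ be a point of a uniform piece at which
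\eqref{eq:DP} holds, rescalings subconverge, and all blow-ups have the
constancy property. Suppose that the condition in (4) fails at $x$ for some
$\delta$. Taking $T=k$ and $\Lambda=k^{s+1}$, we find radii $r_k\le k^{-2}$
and $1$-Lipschitz functions $f_k$ with $f_k(x)=0$,
$\sup_{B(x,r_k)}|f_k|>\delta r_k$ and
\begin{equation}\label{eq:smallgrad}
  \int_{B(x,kr_k)}\biglip f_k\,d\mu\le\frac{\mu(B(x,kr_k))}{k^{s+1}}
  \le\frac{2^s}k\,\mu(B(x,r_k))
\end{equation}
for large $k$. Along a subsequence, the $f_k/r_k$ converge to a nonconstant
$1$-Lipschitz function $f$ on a blow-up $(Y,\nu,o)$.

Fix $R\ge1$ and $\theta$. The functions $f_k^{Rr_k,\theta}/r_k$ converge to
$f^{R,\theta}$. Apply \eqref{eq:DP} to $f_k^{Rr_k,\theta}$. By
\eqref{eq:fold}, \eqref{eq:smallgrad} and Lemma~\ref{lem:lsc},
\[
  \int_{B(o,R/3)}(\tfrac12\biglip f)^p\,d\nu\le2C\theta^2(2R)^s .
\]
Since $\theta$ and $R$ are arbitrary, $\biglip f=0$ $\nu$-a.e. This
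contradicts the constancy property.

\emph{(4) implies (1).} We include a short proof, since \eqref{eq:good}
differs in form from the inequality in \cite{bateli}. Let $F\colon X\to V$ be
Lipschitz, where $V$ has the RNP. We may assume that $V$ is separable. Let
$K$ be a uniform piece, and let $\partial_i$ be the components of $\nabla$.
For $g\in L^1(\mu\mrest K)$, the functional
\[
  V^*\ni\xi\mapsto\int_Kg\,\partial_i(\xi\circ F)\,d\mu
\]
is sequentially weak* continuous by Theorem~\ref{thm:sch}(5). So it is an
element of $V$. This defines a bounded operator from $L^1(\mu\mrest K)$ to
$V$. By the RNP it is represented by some $F_i\in L^\infty(\mu\mrest K;V)$
\cite[Ch.~III]{du}. Thus $\partial_i(\xi\circ F)=\xi\circ F_i$ a.e.~on $K$,
for each $\xi$.

Let $x\in K$ be a density point of $K$ and a Lebesgue point of the $F_i$ at
which the condition in (4) holds. Put $H=F-\sum_iF_i(x)\varphi_i$. For
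$\|\xi\|\le1$,
\[
  \biglip(\xi\circ H)\le\glip\varphi\sum_i\|F_i-F_i(x)\|
  \quad\text{a.e.~on $K$.}
\]
So $\fint_{B(x,Tr)}\biglip(\xi\circ H)\,d\mu\to0$ as $r\to0$, uniformly in
$\xi$. Applying \eqref{eq:good} to all the $\xi\circ H$, we obtain
\[
  \limsup_{y\to x}\frac{\|H(y)-H(x)\|}{d(x,y)}\le\delta\,\glip H
\]
for every $\delta$. So $F$ is differentiable at $x$.

\emph{(4) implies (5).} Let $x\in A$ be a density point of $A$ at which the
condition in (4) holds, and put $f=d_A(x,\cdot)$. By Lemma~\ref{lem:dA}(1)
and Theorem~\ref{thm:sch}(5), $\biglip f\le\chi_{X\setminus A}$ a.e. So
\eqref{eq:good} gives $\biglip f(x)\le\delta$ for every $\delta$.

\emph{(5) implies (4).} Condition (5) gives \eqref{eq:loop} with $k=1$, so
$X$ is a differentiability space by Theorem~\ref{thm:loops}. Suppose that (4)
fails. Then there are $\delta$, a uniform piece $K$ and a non-null set
$S\subset K$ such that, for each $z\in S$ and all $T$ and $\Lambda$, the pair
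$(z,r)$ fails to be good for arbitrarily small $r$. Let $\tilde S\subset K$
be a Borel hull of $S$.

We claim that for each $\eta>0$ there is a compact $A_\eta\subset\tilde S$
with $\mu(\tilde S\setminus A_\eta)\le4\eta$ such that each $x\in A_\eta$
admits a point $y$ with
\begin{equation}\label{eq:far}
  0<d(x,y)\le\eta,\qquad d_{A_\eta}(x,y)\ge\frac{\delta}{48}\,d(x,y).
\end{equation}
Granting this, choose $\eta_j>0$ with $4\sum_j\eta_j<\mu(\tilde S)$ and put
$A=\bigcap_jA_{\eta_j}$. Then $\mu(A)>0$ and $d_A\ge d_{A_{\eta_j}}$ for all
$j$, which contradicts (5).

To prove the claim, let $C_1$ be the constant of Lemma~\ref{lem:lusin} for
$K$, $\varphi$ and $\eta$. Let $O$ be an open neighbourhood of $K$ of finite
measure. Choose $T$ and then $\Lambda$ so that
\[
  \frac{2DC_1}{T}\le\frac\delta4,\qquad
  \frac{T(2T)^s\mu(O)}{\Lambda}\le\eta .
\]
By Vitali's Theorem, finitely many disjoint balls $B(z_i,r_i)\subset O$ cover
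$\tilde S$ up to measure $\eta$, where $z_i\in S$, $2r_i\le\eta$,
$Tr_i\le r_0$ and $(z_i,r_i)$ is not $(\delta,T,\Lambda)$-good. Let $y_i$,
$g_i$, $w_i$ be given by Lemma~\ref{lem:bad}. By Chebyshev's inequality and
\eqref{eq:growth}, the set $E=\bigcup_i\{w_i>1/T\}$ has measure at most
$\eta$. Almost everywhere on $K\setminus E$ we have $|\nabla g_i|\le2D/T$ for
all $i$.

Apply Lemma~\ref{lem:lusin} to the maps $\chi_{K\setminus E}\nabla g_i$. We
get $\frac\delta4$-Lipschitz functions $h_i$ such that all the $d(g_i-h_i)$
vanish a.e.~on a common subset of $K$ whose complement in $K$ has measure at
most $2\eta$. By Lemma~\ref{lem:dA}(2), there is a compact
$A_\eta\subset\tilde S\cap\bigcup_iB(z_i,r_i)$ with
$\mu(\tilde S\setminus A_\eta)\le4\eta$ such that each $g_i-h_i$ is
$3$-Lipschitz for $d_{A_\eta}$. The function $g_i-h_i$ increases by at least
$\delta r_i/4$ from $z_i$ to $y_i$, so $d_{A_\eta}(z_i,y_i)\ge\delta r_i/12$.
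If $x\in B(z_i,r_i)$, both $z_i$ and $y_i$ are within $2r_i$ of $x$. By the
triangle inequality for $d_{A_\eta}$, one of them satisfies \eqref{eq:far}.
\end{proof}

\subsection{Optimality of the exponent}
Bate and Wald \cite[Thm.~1.1]{batewald} construct, for each $s>2$, a compact
Ahlfors $s$-regular differentiability space with the following property: for
each $q\in(s,\infty)$, some Lipschitz map into $\ell_q$ fails to be
differentiable on a set of positive measure.

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Take this space with $2<s<q$. Suppose that \eqref{eq:DP} holds at $x$ with
$(\biglip f)^q$ in place of $(\biglip f)^2$. Fix $\delta$ and $T$, and assume
that $(x,r)$ fails to be $(\delta,T,T^q)$-good for arbitrarily small $r$.

For such $r$, let $g$ and $w$ be given by Lemma~\ref{lem:bad}, and put
$u=g/2$. Then $u\in\test(x,Tr)$, $Mu\ge\delta/12$ on $B(x,r)$, and
$(\biglip u)^q\le T^{-q}+w$. Therefore
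\[
  (\delta/12)^p\mu(B(x,r))\le\bigl(2CT^{-q}+\omega(Tr)\bigr)\mu(B(x,Tr)).
\]
Letting $r\to0$ and using Ahlfors regularity, we get
$(\delta/12)^p\le C'T^{s-q}$ with $C'$ independent of $T$. This is false for
large $T$. So the condition in Theorem~\ref{thm:pirect}(4) holds at $x$.

If this happened at a.e.~$x$, all Lipschitz maps into the RNP space $\ell_q$
would be a.e.~differentiable, a contradiction.
\end{proof}

\section{Technical tools}
\subsection{A random series of Lipschitz functions}\label{subsec:series}
In this subsection we prove Theorem~\ref{thm:weak}. If \eqref{eq:weak} fails,
there are functions whose energy is much smaller than the measure of the set
where they are steep. We arrange such functions so that their steep sets
cover a set of positive measure infinitely often, while the total energy
stays finite. Their sum with random signs then contradicts differentiability.

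We call $y$ a \textbf{witness} for $u$ at $z$ if
$|u(y)-u(z)|>\frac14d(y,z)$.

\begin{proof}[Proof of Theorem~\ref{thm:weak}]
\emph{Step 1: bad balls.} For $j\in\nat$ and $\beta\in(0,1]$, call the ball
$B(x,10R)$ \textbf{$(j,\beta)$-bad} if some $f\in\test(x,R)$ satisfies
\begin{equation}\label{eq:badball}
  \mu\{Mf>\tfrac14\}\ge
  \max\Bigl(2^j\int(\biglip f)^2\,d\mu,\ \beta\,\mu(B(x,10R))\Bigr).
\end{equation}
If $y$ is a witness for such an $f$ at $z$, then $d(y,z)<8R$ and one of the
two points lies in $B(x,R)$. So both lie in $B(x,10R)$.

Let $S(j,\beta)$ be the set of centres of arbitrarily small $(j,\beta)$-bad
balls, and let $\tilde S(j,\beta)$ be a Borel hull of it. Suppose that $\mu$
is pointwise doubling at $x$ and that \eqref{eq:weak} fails at $x$ for every
$C_0$. Then for each $j$ there is $m\in\nat$ with $x\in S(j,1/m)$.

Assume that the theorem is false. Then the Borel set
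$\bigcap_j\bigcup_m\tilde S(j,1/m)$ has positive measure. The sets
$\tilde S(j,1/m)$ increase with $m$, up to null sets. So, by
Lemma~\ref{lem:uniform} and inner regularity, there are numbers $\beta_j>0$
and a uniform piece $K$ such that
\begin{equation}
  \mu(K)>0,\qquad K\subset\tilde S(j,\beta_j)\quad\text{for all $j$.}
\end{equation}

\emph{Step 2: one layer.} Let $j\in\nat$, let $r>0$, and let $E\subset K$ be
Borel with $\mu(E)>0$. We claim that there are a $1$-Lipschitz function $u$
with $|u|\le r$ and a Borel set $F\subset E$ such that
\begin{equation}\label{eq:layer}
  \mu(F)\ge\frac{\beta_j}4\,\mu(E),\qquad
  \int(\biglip u)^2\,d\mu\le2^{1-j}\mu(F),
\end{equation}
and such that $u$ has a witness at each $z\in F$ at distance less than $r$
from $z$.

Put $\eta=\beta_j\mu(E)/4$, and choose an open set $O\supset E$ with
$\mu(O\setminus E)<\eta$. By Vitali's Theorem, countably many disjoint
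$(j,\beta_j)$-bad balls, contained in $O$ and of radius at most $r$, cover
almost all of $S(j,\beta_j)\cap O$. They then cover almost all of $E$, which
lies in a hull of this set. Keep finitely many of them, $B(x_i,10R_i)$, of
total measure at least $\mu(E)/2$.

Let $f_i$ be the corresponding functions, and put $u=\sum_if_i$. Then $u=f_i$
on $B(x_i,10R_i)$. Distinct balls $B(x_i,R_i)$ and $B(x_l,R_l)$ are at
distance at least $9\max(R_i,R_l)$, so $u$ is $1$-Lipschitz. The set
$F_0=\bigcup_i\{Mf_i>\frac14\}$ lies in $O$. By \eqref{eq:badball},
\[
  \mu(F_0)\ge2\eta,\qquad\int(\biglip u)^2\,d\mu\le2^{-j}\mu(F_0).
\]
So $F=F_0\cap E$ satisfies $\mu(F)\ge\mu(F_0)-\eta\ge\mu(F_0)/2$, and
\eqref{eq:layer} follows. Finally, witnesses for the $f_i$ are witnesses for
$u$.

\emph{Step 3: a sequence of layers.} We apply Step 2 repeatedly, in rounds
$j=1,2,\ldots$. In round $j$ we use the parameter $j$, and we take for $E$
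the part of $K$ not yet covered by the sets $F$ of that round. The round ends
when $\mu(E)\le2^{-j}\mu(K)$. By \eqref{eq:layer}, this happens after
finitely many steps, however the radii $r$ are chosen.

The sets $F$ of one round are disjoint, so the functions of round $j$ have
total energy at most $2^{1-j}\mu(K)$. Number the layers of all rounds
consecutively as $(u_m,F_m)$, $m\ge1$. Then
\begin{equation}\label{eq:energy}
  \sum_m\int_K|\nabla u_m|^2\,d\mu\le
  D^2\sum_m\int(\biglip u_m)^2\,d\mu<\infty .
\end{equation}
By the Borel--Cantelli Lemma, a.e.~point of $K$ lies in infinitely many
$F_m$.

It remains to specify the radii. Put $\rho_0=1$, and construct $u_m$ with the
radius $r_m=2^{-m}\rho_{m-1}$. Then choose $\rho_m\in(0,r_m)$ and a Borel set
$K_m\subset K$ with $\mu(K\setminus K_m)<2^{-m}$ such that, for each
$z\in K_m$:
\begin{enumerate}
\item for all $y\in B(z,\rho_m)$,
\begin{equation}\label{eq:egorov}
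  \sum_{i\le m}\bigl|u_i(y)-u_i(z)-\nabla u_i(z)\cdot
  (\varphi(y)-\varphi(z))\bigr|\le\frac{d(y,z)}m;
\end{equation}
\item if $z\in F_m$, then $u_m$ has a witness $y$ at $z$ with
$\rho_m<d(y,z)<r_m$.
\end{enumerate}
This is possible because, at a.e.~$z\in K$, both conditions hold as soon as
$\rho_m$ is small enough. For the first one we use that $u_1,\ldots,u_m$ are
differentiable. The choice of the radii gives
\begin{equation}\label{eq:tail}
  \sum_{i>m}\|u_i\|_\infty\le2^{-m}\rho_m .
\end{equation}

\emph{Step 4: the series.} By \eqref{eq:energy},
$\sum_m|\nabla u_m(z)|^2<\infty$ for a.e.~$z\in K$. For each such $z$, the
series $\sum_m\epsi_m\nabla u_m(z)$ converges almost surely, where the
$\epsi_m$ are independent random signs. By Fubini's Theorem we can fix the
signs so that
\[
  a(z)=\sum_m\epsi_m\nabla u_m(z)
\]
converges for a.e.~$z\in K$. Nothing in Step 3 depends on the signs. Put
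$f=\sum_m\epsi_mu_m$, which is a bounded continuous function.

Call $z\in K$ \textbf{regular} if $a(z)$ converges, $z\in K_m$ for all large
$m$, and $z\in F_m$ for infinitely many $m$. Almost every point of $K$ is
regular. For regular $z$ put
\[
  e_z(y)=f(y)-f(z)-a(z)\cdot(\varphi(y)-\varphi(z)).
\]
Suppose that $\rho_m<d(y,z)\le\rho_{m-1}$. We estimate the terms before $u_m$
by \eqref{eq:egorov} with index $m-1$, and the terms after $u_m$ by
\eqref{eq:tail}. As $m\to\infty$ we get, uniformly in $y$,
\[
  e_z(y)=\epsi_m\bigl(u_m(y)-u_m(z)\bigr)+o(d(y,z)).
\]
The $u_m$ are $1$-Lipschitz, and infinitely many of them have a witness at
$z$ in this range of distances. Therefore
\begin{equation}\label{eq:big}
  \tfrac14\le\biglip e_z(z)\le1 .
\end{equation}
On the other hand, \eqref{eq:egorov} with index $m$ and \eqref{eq:tail} give
$\sup_{B(z,\rho_m)}|e_z|=o(\rho_m)$. Therefore
\begin{equation}\label{eq:small}
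  \smllip e_z(z)=0 .
\end{equation}

\emph{Step 5: the contradiction.} The function $f$ need not be Lipschitz, so
we argue as in Stepanov's Theorem. Since $f$ is bounded, \eqref{eq:big} shows
that $Mf(z)<\infty$ at each regular point. So for some $L$ the compact set
$A=K\cap\{Mf\le L\}$ has positive measure. Let $g$ be an $L$-Lipschitz
extension of $f|_A$ to $X$. Then $|f-g|\le2L\dist(\cdot,A)$ on $X$.

Choose a regular point $z\in A$ at which $g$ is differentiable and
\eqref{eq:nonporous} holds. Then
\[
  e_z(y)=\bigl(\nabla g(z)-a(z)\bigr)\cdot(\varphi(y)-\varphi(z))+o(d(y,z)).
\]
By \eqref{eq:small} and \eqref{eq:unif1}, $\nabla g(z)=a(z)$. But then
$\biglip e_z(z)=0$, which contradicts \eqref{eq:big}.
\end{proof}

\subsection{Prescribing differentials}\label{subsec:lusin}
It remains to prove Lemma~\ref{lem:lusin}. We use the same sawtooth functions
for all the $a_i$, so that the constant does not depend on their number.

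\begin{proof}[Proof of Lemma~\ref{lem:lusin}]
We may assume that $n\ge1$, $\alpha=1$, $\mu(K)=1$ and $\eta<1$. Write
$a_i=\sum_{j\ge0}b_{i,j}$, where each $b_{i,j}\colon K\to\real^n$ is Borel,
takes finitely many values, and satisfies $|b_{i,j}|\le2\cdot4^{-j}$.

Fix $j$. By inner regularity there are a compact $K_j\subset K$ with
$\mu(K\setminus K_j)\le2^{-j-2}\eta$ and a number $\sigma_j\in(0,1)$ such
that $b_{i,j}(x)=b_{i,j}(y)$ for all $i$ whenever $x,y\in K_j$ and
$d(x,y)<\sigma_j$.

Put $\eta_j=2^{-j-2}\eta/n$. For $t\in\real$ consider the closed set
\[
  P_j=t+[0,(1-\eta_j)\sigma_j]+\sigma_j\mathbb Z .
\]
Averaging over $t\in[0,\sigma_j]$, we can choose $t$ so that
$A_j=K_j\cap\varphi^{-1}(P_j^n)$ satisfies
$\mu(K\setminus A_j)\le2^{-j-1}\eta$. Let
$\psi_j\colon\real\to[0,\sigma_j]$ be continuous and $\sigma_j$-periodic,
with slope $1$ on each interval of $P_j$, and affine on each complementary
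interval. Then $\glip{\psi_j}\le1/\eta_j$. On $A_j$ define
\[
  h_{i,j}=b_{i,j}\cdot
  \bigl(\psi_j\circ\varphi_1,\ldots,\psi_j\circ\varphi_n\bigr).
\]
Near each $x\in A_j$, this function differs from $b_{i,j}(x)\cdot\varphi$ by
a constant. Treating separately the pairs of points at distance less than
$\sigma_j$ and the remaining pairs, we get
\[
  \glip{h_{i,j}}\le4n\,4^{-j}\max\bigl(\glip\varphi/\eta_j,1\bigr)
  \le C_1\,2^{-j-1},
\]
where $C_1$ depends only on $n$, $\glip\varphi$ and $\eta$.

Let $A=\bigcap_jA_j$, so that $\mu(K\setminus A)\le\eta$. Let $h_i$ be a
$C_1$-Lipschitz extension of $\sum_jh_{i,j}$ from $A$ to $X$. Fix $x\in A$
and $J\in\nat$. On a neighbourhood of $x$ in $A$, the function $h_i$ differs
from $\sum_{j\le J}b_{i,j}(x)\cdot\varphi$ by a $C_12^{-J}$-Lipschitz
function. Letting $J\to\infty$ gives \eqref{eq:lusin}. By
Theorem~\ref{thm:sch}(1), the same observation gives
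\[
  \Bigl|dh_i-\sum_{j\le J}b_{i,j}\cdot d\varphi\Bigr|\le C_12^{-J}
  \quad\text{a.e.~on $A$,}
\]
and so $dh_i=a_i\cdot d\varphi$ a.e.~on $A$.
\end{proof}

\end{document}
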